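# The argument principle for families of analytic discs and Siu's theorem for pluriharmonic currents

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a positive current on a compact Kähler manifold lies below a closed positive current exactly when it satisfies Bézout's inequality (Theorem 2.1).

For a continuous family of analytic discs in $\mathbb C^n$, with any number of parameters, this is a converse to the argument principle. The family is part of a closed positive current on $\mathbb P^n$ if and only if the mean number of zeros of a polynomial on the discs grows at most linearly with the degree (Theorem 1). The criterion also shows that every positive $dd^c$-closed current is dominated by a closed one (Theorem 2).

The main application is Theorem 3: Siu's analyticity theorem holds for positive $dd^c$-closed currents of every bidimension on every compact Kähler manifold. This answers, in the Kähler case, a question of Dinh, Nguyen and Nguyen.

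## 1. The problems, the main results and comments

### 1.1. Problems and definitions

Agranovsky [Ag] studies families of analytic discs attached to a real manifold. His guiding idea, inspired by the linking theorem of Alexander and Wermer [AW], is that counting zeros along such a family should force it onto a complex variety. Theorem 4 of [Ag] is a statement of this kind. The counting there is confined to real-analytic families and to dimension at most two, and the closing section proposes currents as a way to relax the smoothness.

We pursue this idea for currents, in all dimensions. We do not treat the Morera problems of [Ag], and we use none of its results.

Put $dd^c=\frac{i}{2\pi}\partial\bar\partial$. A current $T$ of bidimension $(q,q)$ is *positive* if it is nonnegative on strongly positive test forms. It is *pluriharmonic* if $dd^cT=0$. We say that $S$ *dominates* $T$, and write $T\le S$, if $S-T$ is positive.

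A *family of analytic discs* is a continuous map $(\zeta,t)\mapsto g_t(\zeta)$ on $\overline\Delta\times M$, holomorphic in $\zeta\in\Delta$. Here $M$ is a compact metric space with a finite Borel measure $\lambda$. The family defines two currents,
$$\langle T,\psi\rangle=\int_M\int_\Delta g_t^*\psi\,d\lambda(t),\qquad
\langle T^{\rm gr},\psi\rangle=\int_M\int_\Delta \log|\zeta|^{-2}\,g_t^*\psi\,d\lambda(t).$$
Closed positive currents are the natural generalization of complex varieties, so the first question is the following.

**Closing problem.** *When is $T$ dominated by a closed positive current?*

By Jensen's formula, $dd^cT^{\rm gr}$ is the distribution of the boundary points of the discs minus the distribution of their centres. If the two agree, then $T^{\rm gr}$ is pluriharmonic. The same holds for normalized limits of such currents with masses tending to infinity. These currents need not be closed.

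A positive pluriharmonic current $T$ of any bidimension $(q,q)$ has a multiplicity at each point $x$, its *Lelong number*. In local coordinates centred at $x$,
$$\nu(T,x)=\lim_{r\to0}\nu(T,x,r),\qquad \nu(T,x,r)=r^{-2q}\int_{|z|<r}T\wedge(dd^c|z|^2)^q .$$
Put $E_c(T)=\{x:\nu(T,x)\ge c\}$.

**Analyticity problem.** *Let $T$ be a positive pluriharmonic current on a compact complex manifold, and let $c>0$. Is $E_c(T)$ a complex variety?*

### 1.2. The main results

For a family of discs in $\mathbb C^n$ and a polynomial $P$, let $N(P,t)$ be the number of zeros of $P\circ g_t$ in $\Delta$, with $N(P,t)=0$ if $P\circ g_t\equiv0$. When $P$ has no zero on the curve $g_t(\partial\Delta)$, this is the winding number of $P$ along that curve.

**Theorem 1.** *For a family of analytic discs in $\mathbb C^n$, $n\ge2$, the following are equivalent.*

(i) *There is a constant $C$ such that $\int_MN(P,t)\,d\lambda(t)\le C\deg P$ for all polynomials $P\ne0$.*

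(ii) *The current $T$ of the family has finite mass and is dominated by a closed positive current on $\mathbb P^n$.*

From now on $X$ is a connected compact Kähler manifold of dimension $n\ge2$, with Kähler form $\omega$ normalized by $\int\omega^n=1$. We take $1\le q\le n-1$ and put $p=n-q$. The mass of a positive current of bidimension $(q,q)$ is $\|T\|=\langle T,\omega^q\rangle$. That of a positive $(q,q)$-form is $\|\Theta\|=\int\Theta\wedge\omega^p$.

**Theorem 2.** *Every positive pluriharmonic current $T$ of bidimension $(q,q)$ on $X$ is dominated by a closed positive current $S$ with $\|S\|\le C\|T\|$. The constant $C$ depends only on $(X,\omega)$.*

**Theorem 3.** *Let $T$ be a positive pluriharmonic current of bidimension $(q,q)$ on $X$. Then, for every $c>0$, the set $E_c(T)$ is an analytic subset of $X$ of dimension at most $q$.*

Theorem 2 places $E_c(T)$ inside a variety. Theorem 3 says more: the whole level set is a variety, including its parts of dimension less than $q$.

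### 1.3. History of the problems

The criteria of Alexander and Wermer [AW] and of Harvey and Lawson [HL2] use *lower* bounds for linking numbers to produce a variety with a given boundary. Theorem 1 uses an *upper* bound to continue a family beyond its boundary. For one disc it reduces, by Siu's theorem, to the familiar fact that a Bézout estimate characterizes algebraic curves.

For closed currents, Theorem 3 is the theorem of Siu [Si]. Dinh and Lawrence [DL] extended it to rectifiable pluriharmonic currents. The closest earlier work is that of Dinh, Nguyen and Nguyen [DNN], who pose the analyticity problem, treat bidimension $(1,1)$, and obtain further results in higher bidimension. As far as we know, the full statement of Theorem 3 is new for $2\le q\le n-1$, even when $X=\mathbb P^n$.

Several of our tools are borrowed.

- The duality argument is of the type used by Harvey and Lawson [HL1] and by Lamari [La].
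- The use of the Monge–Ampère equation in Lemma 3.2 is Chiose's device [Ch], developed by Popovici [Po] and by Lehmann and Xiao [LX]. On surfaces, an inequality of this kind also follows from the energy estimate of Fornæss and Sibony [FS].
- The kernels of Section 3.2 go back to [DP] and [DS1].
- Strict transforms of pluriharmonic currents were studied in [AB2] and [DS2].
- Section 5 uses the Lelong–Skoda transform, introduced on Kähler manifolds by Vigny [Vi].

We prove the versions of these tools that we need.

### 1.4. Results used without proof

Besides standard facts about positive currents and Kähler manifolds [De], we use the following.

**(L)** If $T$ is positive and pluriharmonic, then for almost all $r_1<r_2$
$$\nu(T,x,r_2)-\nu(T,x,r_1)=\int_{r_1<|z|<r_2}T\wedge(dd^c\log|z|^2)^q .$$
Hence $\nu(T,x)$ exists and is upper semicontinuous in $x$ [Sk]. It does not depend on the coordinates [AB1].

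**(S)** If $S$ is closed and positive of bidimension $(q,q)$, then $E_c(S)$ is analytic of dimension at most $q$. If $S$ has bidegree $(1,1)$, it gives no mass to analytic sets of codimension at least two, and $1_DS=(\min_D\nu(S,\cdot))\,[D]$ for every irreducible hypersurface $D$ [Si], [De].

**(Y)** Every smooth positive volume form of total mass one on $X$ equals $\beta^n$ for some Kähler form $\beta$ cohomologous to $\omega$ [Ya].

**(T)** Every Kähler form in the Fubini–Study class of $\mathbb P^n$ is a uniform limit of forms $d^{-1}dd^c\log\sum|P_j|^2$, where the $P_j$ are homogeneous of degree $d$ and have no common zero [Ti].

**(H)** An irreducible analytic set $Z\subset X$ has a smooth strict transform after finitely many blow-ups with smooth centres lying over its singular locus (Hironaka; see [BM]).

## 2. Reduction to a criterion for domination

### 2.1. The criterion

**Theorem 2.1.** *For a positive current $T$ of bidimension $(q,q)$ on $X$, the following are equivalent.*

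(a) *There is a constant $B$ such that $\langle T,\Theta\rangle\le B\|\Theta\|$ for all smooth, closed, strongly positive $(q,q)$-forms $\Theta$.*

(b) *$T$ is dominated by a closed positive current $S$.*

*If (a) holds, one can take $\|S\|\le CB$, with $C$ depending only on $(X,\omega)$.*

### 2.2. Derivation of Theorems 1 and 2

**Proof of Theorem 2.** Let $\Theta$ be as in (a), and let $\Theta_0$ be its harmonic representative. The integrals of $\Theta$ against a fixed basis of harmonic forms are $O(\|\Theta\|)$, so $\sup|\Theta_0|\le C\|\Theta\|$. By the $\partial\bar\partial$-lemma, $\Theta-\Theta_0$ is $dd^c$-exact. Therefore
$$\langle T,\Theta\rangle=\langle T,\Theta_0\rangle\le C\|T\|\,\|\Theta\|,$$
and Theorem 2.1 applies. $\square$

The same computation, applied to $S$, proves the implication (b) $\Rightarrow$ (a).

**Proof of Theorem 1.** Assume (i). Let $P_0,\dots,P_k$ be homogeneous of degree $d$, with no common zero on $\mathbb P^n$. By Crofton's formula, $\int_\Delta g_t^*dd^c\log\sum|P_j|^2$ is the mean of $N(\sum a_jP_j,t)$ over unit vectors $a$. Hence
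$$\Big\langle T,\ d^{-1}dd^c\log\sum|P_j|^2\Big\rangle\le C .$$
The case $d=1$ shows that $T$ has finite mass. By (T), $\langle T,\Theta\rangle\le C\|\Theta\|$ for all Kähler forms $\Theta$, and so for all smooth closed positive $(1,1)$-forms. Theorem 2.1 gives (ii).

Conversely, let $T\le S$ with $S$ closed and positive. Homogenize $P$, let $d=\deg P$, and put $\Theta_\varepsilon=dd^c\log(|P|^2+\varepsilon|Z|^{2d})$. This is a smooth closed positive form of mass $d$, and
$$\liminf_{\varepsilon\to0}\int_\Delta g_t^*\Theta_\varepsilon\ge N(P,t).$$
By Fatou's lemma, $\int N(P,t)\,d\lambda\le\liminf\langle S,\Theta_\varepsilon\rangle=d\|S\|$. $\square$

### 2.3. The role of the hypotheses

Theorem 3 has no local version. In the bidisc, the current $(2+\operatorname{Re}z_1)[z_2=0]$ is positive and pluriharmonic, and its level set $E_2$ is a half-disc.

Theorem 2 fails on general compact complex manifolds. The form $|z|^{-2}dd^c|z|^2$ descends to a positive definite pluriharmonic form on the standard Hopf surface. A closed current dominating it would be a Kähler current. The surface would then be bimeromorphic to a Kähler manifold [DP], which is impossible since its first Betti number is one.

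## 3. Proof of Theorem 2.1

### 3.1. The plan

It remains to prove (a) $\Rightarrow$ (b). By duality, we have to bound $\langle T,G\rangle$ for all positive *pluriharmonic* forms $G$, whereas (a) gives a bound only for *closed* forms.

We first replace $T$ by smooth forms. Then we use Yau's theorem to choose a Kähler metric adapted to both $T$ and $G$. In this metric $T\wedge G$ is controlled by the two traces. The integral of one trace is bounded by (a), and that of the other is cohomological.

### 3.2. Smoothing

Choose finitely many charts $z_a$ and cut-off functions $\chi_a$, supported in them, with no common zero. On $X\times X$ put
$$\delta(x,y)=\sum_a\chi_a(x)^2\chi_a(y)^2|z_a(x)-z_a(y)|^2+\delta_0(x,y).$$
Here $\delta_0\ge0$ is smooth, vanishes near the diagonal, and is chosen so that $\delta>0$ off the diagonal. In any chart, near the diagonal,
$$\delta(x,y)=\sum h_{j\bar k}(x,y)\,(x_j-y_j)\overline{(x_k-y_k)},\tag{1}$$
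where $(h_{j\bar k})$ is smooth and positive definite.

Thus $\delta$ is locally the squared norm of a holomorphic section of a Hermitian vector bundle. Hence $dd^c\log\delta\ge-A(\omega_x+\omega_y)$ for some constant $A$. It follows that the closed forms
$$\Omega_\varepsilon=A(\omega_x+\omega_y)+dd^c\log(\delta+\varepsilon^2),\qquad\varepsilon>0,$$
are smooth and semipositive.

**Lemma 3.1.** *Suppose that $T$ satisfies (a). There are smooth positive $(p,p)$-forms $T_\varepsilon$, and a constant $C_1$ depending only on $(X,\omega)$, such that:*

1. *$\int T_\varepsilon\wedge\beta^q\le C_1B$ for every Kähler form $\beta$ cohomologous to $\omega$;*
2. *$\liminf_{\varepsilon\to0}\int T_\varepsilon\wedge G\ge\langle T,G\rangle$ for every smooth strongly positive $(q,q)$-form $G$.*

*Proof.* For a $(q,q)$-form $G$, put $L_\varepsilon G(y)=\int_x\Omega_\varepsilon^n\wedge G(x)$. Define $T_\varepsilon$ by $\int T_\varepsilon\wedge G=\langle T,L_\varepsilon G\rangle$. The kernel is smooth and $L_\varepsilon$ preserves strong positivity, so $T_\varepsilon$ is a smooth positive form.

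The form $L_\varepsilon(\beta^q)$ is closed and strongly positive. Its mass depends only on cohomology classes and equals $A^n\binom np$. This proves 1.

Let $0\le\chi\le1$ be a compactly supported smooth function on $\mathbb R$. Inserting the factor $\chi(\delta/\varepsilon^2)$ in the integral defining $L_\varepsilon G$ can only decrease $\langle T,L_\varepsilon G\rangle$. Use the coordinates $y$ and $\zeta=(x-y)/\varepsilon$. Uniformly for bounded $\zeta$, we have $G(x)\to G(y)$ and, by (1),
$$\Omega_\varepsilon\to2A\omega_y+dd^c\log(1+|\zeta|_y^2),$$
where $|\cdot|_y$ is the norm defined by $h(y,y)$.

Integration in $\zeta$ retains only the part of the $n$-th power that has full degree in $\zeta$. So the truncated integral tends uniformly to $c_\chi G(y)$, where
$$c_\chi=\int_{\mathbb C^n}\chi(|\zeta|^2)\,\big(dd^c\log(1+|\zeta|^2)\big)^n .$$
As $\chi$ increases to $1$, so does $c_\chi$. This proves 2. $\square$

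### 3.3. Bézout's inequality for pluriharmonic forms

**Lemma 3.2.** *Let $U$ be a smooth positive $(p,p)$-form with $\int U\wedge\beta^q\le B_1$ for all Kähler forms $\beta$ cohomologous to $\omega$. Let $G$ be a smooth strongly positive $(q,q)$-form with $dd^cG=0$. Then*
$$\int U\wedge G\le c_nB_1\|G\|,$$
*where $c_n$ depends only on $n$.*

*Proof.* By adding small multiples of $\omega^p$ and $\omega^q$, we may assume that $U\wedge G>0$ everywhere. Put $I=\int U\wedge G$. By (Y), choose $\beta$ cohomologous to $\omega$ with $U\wedge G=I\beta^n$. Define nonnegative functions $u$ and $g$ by
$$U\wedge\beta^q=u\beta^n,\qquad G\wedge\beta^p=g\beta^n .$$

At each point, $\beta^q$ lies in the interior of the strongly positive cone, and the $\beta$-norm of $G$ is bounded by a constant times $g$. Hence $c_ng\beta^q-G$ is strongly positive for a suitable $c_n$. Wedging with $U$ gives $I\le c_nug$ at every point.

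Take square roots and integrate against the probability measure $\beta^n$. The Cauchy–Schwarz inequality gives
$$I\le c_n\Big(\int U\wedge\beta^q\Big)\Big(\int G\wedge\beta^p\Big).$$
Since $\beta^p-\omega^p$ is $dd^c$-exact, the last integral equals $\|G\|$. $\square$

Put $B_2=c_nC_1B$. The two lemmas give
$$\langle T,G\rangle\le B_2\|G\|\tag{2}$$
for all smooth strongly positive $G$ with $dd^cG=0$. In particular $\|T\|\le B_2$.

### 3.4. The separation argument

The set
$$\mathcal K=\{T+P:\ P\text{ positive},\ \|T+P\|\le B_2\}$$
is nonempty, convex and weakly compact. Suppose that it contains no closed current. By the Hahn–Banach theorem, there is a smooth real $(q,q)$-form $H$ that annihilates all closed currents and is strictly positive on $\mathcal K$. Testing with $dd^c$-exact currents and with $\omega^p$ gives
$$dd^cH=0,\qquad\int H\wedge\omega^p=0 .$$

Let $s$ be the least number for which $G=H+s\omega^q$ is strongly positive. Then $dd^cG=0$ and $\|G\|=s$. At some point, $G$ lies on the boundary of the strongly positive cone. So there is a positive current $P$, supported at that point, with $\langle P,G\rangle=0$ and $\|P\|=B_2-\|T\|$. By (2),
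$$0<\langle T+P,H\rangle=\langle T,G\rangle-sB_2\le0 .$$
This contradiction proves Theorem 2.1. $\square$

## 4. Proof of Theorem 3 in bidegree $(1,1)$

Throughout this section, $R$ is a positive pluriharmonic $(1,1)$-current on $X$. By the $\partial\bar\partial$-lemma, its value on a closed $(n-1,n-1)$-form depends only on the class of that form. By duality, $R$ therefore has a class $\{R\}\in H^{1,1}(X,\mathbb R)$.

### 4.1. Strict transforms

**Lemma 4.1.** *Let $D$ be a smooth hypersurface in a compact Kähler manifold $Y$ of dimension $n$. Let $Q$ be a positive pluriharmonic $(1,1)$-current on $Y\setminus D$, dominated there by a closed positive current $S$ defined on all of $Y$. Then the extension of $Q$ by zero is pluriharmonic on $Y$.*

*Proof.* The domination shows that $Q$ has finite mass. Let $\sigma$ be the canonical section of $\mathcal O(D)$, with a metric such that $v=\log|\sigma|^2\le0$. Off $D$ we have $dd^cv=-\theta$, where $\theta$ is the smooth curvature form. Put
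$$\gamma_k=k^{-2}\,1_{\{v\ge-2k\}}\,\tfrac{i}{2\pi}\partial v\wedge\bar\partial v .$$

Choose a smooth convex function $\psi$, constant near $-\infty$, with $\psi''\ge1$ on $[-2,0]$. Then $\psi(v/k)$ is smooth on $Y$, and $dd^c\psi(v/k)\ge\gamma_k-C\omega_Y/k$. Since $S$ is closed,
$$\int Q\wedge\gamma_k\wedge\omega_Y^{n-2}\le\int S\wedge\gamma_k\wedge\omega_Y^{n-2}\le C/k .\tag{3}$$

Let $\chi$ be smooth, equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$, and put $\chi_k=\chi(v/k)$. For a smooth form $\varphi$ of bidegree $(n-2,n-2)$, we have $\langle Q,dd^c(\chi_k\varphi)\rangle=0$.

By (3), the term containing $dd^c\chi_k$ is $O(1/k)$. By (3) and the Cauchy–Schwarz inequality, the terms containing one derivative of $\chi_k$ are $O(k^{-1/2})$. Hence $\langle Q,\chi_k\,dd^c\varphi\rangle\to0$, as required. $\square$

Let $Z\ne X$ be a connected compact complex submanifold. We define a map $\pi:Y\to X$, a smooth hypersurface $E\subset Y$, a current $R'$ on $Y$ and a number $m(R,Z)$. By Theorem 2, fix a closed positive current $S\ge R$.

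*Suppose that $Z$ is a hypersurface.* Put $Y=X$, $\pi=\mathrm{id}$, $E=Z$ and $R'=1_{X\setminus Z}R$. By Lemma 4.1, both $R'$ and $1_ZR$ are pluriharmonic. The current $1_ZR$ lies between $0$ and $1_ZS$, which is a multiple of $[Z]$. So $1_ZR=h[Z]$ for a bounded function $h\ge0$. This function is pluriharmonic on the compact manifold $Z$, hence constant. We call the constant $m(R,Z)$.

*Suppose that $Z$ has codimension at least two.* Let $\pi:Y\to X$ be the blow-up of $Z$, with exceptional divisor $E$. The manifold $Y$ is Kähler. Transport $R$ to $Y\setminus E$ and extend it by zero to get $R'$. Since $R'\le\pi^*S$, Lemma 4.1 shows that $R'$ is pluriharmonic. Neither $S$ nor $R$ gives mass to $Z$, so $\pi_*R'=R$. The kernel of $\pi_*$ on $H^{1,1}(Y,\mathbb R)$ is spanned by $\{E\}$. We may therefore define $m(R,Z)$ by
$$\{R'\}=\pi^*\{R\}-m(R,Z)\{E\}.\tag{4}$$

In both cases, (4) holds and $R'$ gives no mass to $E$. We call $R'$ the *strict transform* of $R$.

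### 4.2. Comparison of multiplicities

**Lemma 4.2.** *Let $x\in Z$. Then:*

1. $m(R,Z)\ge0$;
2. $m(R,\{x\})=\nu(R,x)$;
3. $m(R',\pi^{-1}(x))=\nu(R,x)-m(R,Z)$;
4. $\nu(R,x)\ge m(R,Z)$.

*Proof.* 1. This is clear for a hypersurface, so let $k=\dim Z\le n-2$. Take $\sigma$ and $\theta$ as in Lemma 4.1, for the divisor $E$. Then
$$\theta+dd^c\log(|\sigma|^2+\varepsilon)\ge\frac{\varepsilon}{|\sigma|^2+\varepsilon}\,\theta .$$
Wedge this with $R'$ and with $\Theta=\pi^*\omega^k\wedge\omega_Y^{n-k-2}$, and integrate. Since $R'$ gives no mass to $E$, the right side tends to zero with $\varepsilon$. Thus $\{R'\}\cdot\{E\}\cdot\{\Theta\}\ge0$.

Now insert (4). The term containing $\pi^*\{R\}$ vanishes, because $\dim Z=k$. The class $-\{E\}$ restricts to the hyperplane class on each fibre of $E\to Z$. So the remaining term is $m(R,Z)$ times a positive number.

2\. Take $Z=\{x\}$, coordinates $z$ centred at $x$, and a cut-off function $\chi$ equal to $1$ near $x$. The form $\eta=dd^c(\chi\log|z|^2)$ on $X\setminus\{x\}$ extends to a smooth form on $Y$ representing $-\{E\}$. By (4),
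$$\int_{X\setminus\{x\}}R\wedge\eta^{n-1}=-m(R,\{x\}).$$

In the ball $|z|<r$, replace $\log|z|^2$ by $\log r^2-1+|z|^2/r^2$. This gives a function of class $C^{1,1}$. Let $\eta_r$ be the corresponding form. Its power $\eta_r^{n-1}$ is $dd^c$-exact. If $R$ gives no mass to the sphere $|z|=r$, mollification therefore shows that $\int R\wedge\eta_r^{n-1}=0$. In other words,
$$\int_{X\setminus\{|z|\le r\}}R\wedge\eta^{n-1}=-\nu(R,x,r).$$
Let $r\to0$.

3\. If $Z$ is a point, both sides vanish. If $Z$ is a hypersurface, the claim follows from 2 and the decomposition $R=R'+m(R,Z)[Z]$.

In the other cases, let $\tau:Y_1\to X$ be the blow-up of the product of the ideals of $x$ and $Z$. It can be obtained in two ways:

- blow up $Z$, and then the fibre $\pi^{-1}(x)$;
- blow up $x$, and then the strict transform of $Z$.

Let $F_1$ be the exceptional divisor lying over $x$, and let $E_1$ be the one dominating $Z$. The pull-back of $E$ to $Y_1$ is $E_1+F_1$. Both constructions give the same strict transform $R''$ of $R$, since it has no mass on $E_1\cup F_1$. Applying (4) twice in each order, and using 2, we obtain
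$$\begin{aligned}\{R''\}&=\tau^*\{R\}-m(R,Z)\{E_1+F_1\}-m(R',\pi^{-1}(x))\{F_1\}\\&=\tau^*\{R\}-\nu(R,x)\{F_1\}-b'\{E_1\}\end{aligned}$$
for some number $b'$. The classes $\{E_1\}$ and $\{F_1\}$ are linearly independent. Comparing the coefficients of $\{F_1\}$ proves 3.

4\. This follows from 3 and from 1, applied on $Y$. $\square$

### 4.3. Propagation of multiplicity

**Lemma 4.3.** *Let $Z\ne X$ be a connected compact complex submanifold of positive dimension. If $E_c(R)\cap Z$ is not contained in a proper analytic subset of $Z$, then $Z\subset E_c(R)$.*

*Proof.* Put $b=m(R,Z)$. By part 4 of Lemma 4.2, it is enough to show that $b\ge c$. Suppose that $b<c$.

Apply Theorem 2 on $Y$ to get a closed positive current $S_1\ge R'$. The current $S_0=1_{Y\setminus E}S_1$ is closed by (S). It still dominates $R'$, because $R'$ gives no mass to $E$.

Let $x\in E_c(R)\cap Z$ and $y\in\pi^{-1}(x)$. Part 4 of Lemma 4.2, applied on $Y$, together with part 3, gives
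$$\nu(S_0,y)\ge\nu(R',y)\ge m(R',\pi^{-1}(x))=\nu(R,x)-b\ge c-b>0 .$$
Thus the analytic set $E\cap E_{c-b}(S_0)$ contains the entire fibre over each point of $E_c(R)\cap Z$.

The points of $Z$ whose fibres lie in this analytic set form an analytic subset of $Z$. By hypothesis, that subset is all of $Z$. So $\nu(S_0,\cdot)\ge c-b$ on $E$, and (S) gives $S_0\ge(c-b)[E]$. This contradicts the definition of $S_0$. $\square$

### 4.4. The final step

Let $V$ be the smallest analytic subset of $X$ containing $E_c(R)$. By Theorem 2 and (S), $V\ne X$. Let $Z$ be an irreducible component of $V$. By minimality, $E_c(R)\cap Z$ is not contained in a proper analytic subset of $Z$. In particular, if $Z$ is a point, it belongs to $E_c(R)$.

Suppose that $\dim Z>0$. Resolve $Z$ by (H), and take the successive strict transforms of $R$. The Lelong numbers are unchanged away from the exceptional set, which lies over the singular locus of $Z$. Images of analytic sets under proper maps are analytic, so the hypothesis of Lemma 4.3 holds for the smooth strict transform of $Z$.

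It follows that $\nu(R,\cdot)\ge c$ on the regular part of $Z$. By upper semicontinuity, the same holds on all of $Z$. Hence $E_c(R)=V$, and Theorem 3 is proved for $q=n-1$.

## 5. End of the proof of Theorem 3: the other bidegrees

Let $T$ be positive and pluriharmonic of bidimension $(q,q)$, with $1\le q\le n-2$.

**Lemma 5.1.** *There are a positive pluriharmonic $(1,1)$-current $R$ and a constant $\kappa>0$ such that $\nu(R,x)=\kappa\,\nu(T,x)$ for all $x\in X$.*

*Proof.* **Construction.** Off the diagonal of $X\times X$, put
$$\Omega=A(\omega_x+\omega_y)+dd^c\log\delta .$$
By (1), this extends to a smooth closed semipositive form on the blow-up of the diagonal. The projection $(x,y)\mapsto y$ is a proper submersion on that blow-up. Hence the operator
$$K\varphi(y)=\int_x\Omega^{q+1}\wedge\varphi(x)$$
sends smooth $(n-1,n-1)$-forms continuously to smooth $(q,q)$-forms. It preserves strong positivity and takes $dd^c$-exact forms to $dd^c$-exact forms. Therefore $\langle R,\varphi\rangle=\langle T,K\varphi\rangle$ defines a positive pluriharmonic current $R$.

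**Passage to a tangent current.** Fix $x_0$, and choose coordinates centred at $x_0$ in which the matrix $h(x_0,x_0)$ of (1) is the identity. Write $\omega_0=dd^c|z|^2$ and $\alpha=dd^c\log|z|^2$. Take a smooth function $f\ge0$, supported in $(0,1)$, with $\int f(r)\,d(r^{2n-2})=1$. Put
$$\varphi_\rho(x)=\rho^{2-2n}f(|x|/\rho)\,\omega_0^{n-1}.$$
Then $\nu(R,x_0)=\lim_{\rho\to0}\langle T,K\varphi_\rho\rangle$.

Near the diagonal, $|\Omega|\le C|x-y|^{-2}$. Since $q+1<n$, it follows that
$$|K\varphi_\rho(y)|\le C\rho^2(|y|+\rho)^{-2q-2}$$
in the chart, and $K\varphi_\rho=O(\rho^2)$ outside it. By (L), the mass of $T$ in the ball of radius $r$ is $O(r^{2q})$. So the region outside the ball $|y|\le L\rho$ contributes $O(L^{-2})+O(\rho^2)$ to $\langle T,K\varphi_\rho\rangle$.

Now dilate both variables by the factor $1/\rho$. The form $\varphi_\rho$ becomes $\varphi_1$. The form $\Omega$ converges off the diagonal to $\vartheta=dd^c\log|x-y|^2$, with the uniform bound $C|x-y|^{-2}$ on bounded sets. Thus the dilates of $K\varphi_\rho$ converge locally uniformly to
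$$K_0(y)=\int_{x\in\mathbb C^n}\vartheta^{q+1}\wedge\varphi_1(x).$$
Along a subsequence, the dilates of $T$ converge to a positive current $T_0$ on $\mathbb C^n$. By the estimate for the outer region,
$$\nu(R,x_0)=\langle T_0,K_0\rangle .$$
Moreover, (L) gives
$$\int_{|y|<r}T_0\wedge\omega_0^q=\nu(T,x_0)\,r^{2q},\qquad T_0\wedge\alpha^q=0\ \text{ on }\mathbb C^n\setminus\{0\}.\tag{5}$$

**Use of symmetry.** The form $K_0$ is invariant under $U(n)$. At a point $y\ne0$, the $(q,q)$-forms invariant under the stabilizer $U(n-1)$ are spanned by $\omega_0^q$ and $\alpha^q$. Hence
$$K_0=a(|y|)\,\omega_0^q+b(|y|)\,\alpha^q$$
for some functions $a$ and $b$. By (5), $T_0$ has no mass at the origin, and
$$\nu(R,x_0)=\kappa\,\nu(T,x_0),\qquad \kappa=\int_0^\infty a(r)\,d(r^{2q}).$$
The constant $\kappa$ does not depend on $x_0$ or on $T$.

To see that it is positive, note that the current of integration over a linear subspace $\mathbb C^q$ also satisfies (5), with Lelong number one. So $\kappa$ is the integral of $\vartheta^{q+1}\wedge\varphi_1(x)$ over $\mathbb C^n\times\mathbb C^q$.

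At a point of this space with $x\notin\mathbb C^q$, the semipositive forms $\vartheta$ and $\omega_0(x)$ have ranks $n-1$ and $n$, and their sum is positive definite. Since $q+1\le n-1$, simultaneous diagonalization gives $\vartheta^{q+1}\wedge\omega_0(x)^{n-1}>0$. Thus $\kappa>0$. $\square$

By Lemma 5.1, $E_c(T)=E_{\kappa c}(R)$, and this set is analytic by Section 4. If $S\ge T$ is the closed current given by Theorem 2, then $E_c(T)\subset E_c(S)$. So $\dim E_c(T)\le q$ by (S). The proof of Theorem 3 is complete. $\square$

## 6. Concluding remarks

- **The centres of the discs.** Condition (i) of Theorem 1 can often be checked on the centres alone. Let $K$ be the union of the closed discs, and suppose that
$$\int_M\log|P(g_t(0))|\,d\lambda\ge\lambda(M)\log\sup_K|P|-C\deg P$$
for all polynomials $P\ne0$. By Jensen's formula, each shrunken family $g_t(r\zeta)$, $0<r<1$, satisfies (i). It is therefore part of a closed positive current on $\mathbb P^n$, however irregular its dependence on $t$.

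- **Comments on the proof.** Theorem 2 is used on $X$ and again on its blow-ups. On $X$, it confines the level set to a variety. On a blow-up, it shows that the multiplicity cannot exceed its generic value by a fixed amount on a Zariski dense set.

- **Non-Kähler manifolds.** By Section 2.3, the method does not extend to arbitrary compact complex manifolds. We do not know whether Theorem 3 holds there for $q\ge2$.
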